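\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}{Proposition}
\renewcommand{\thepro}{\Alph{pro}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Frog processes on general graphs]{Recurrence and transience of frog processes on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the frog process is recurrent on every infinite, connected, locally finite graph if $600\deg(x)$ frogs sleep at each site $x$. If the frogs are mortal, but survive $t$ steps with probability at least $t^{-1/2}$, then all of them are still woken up with positive probability. Kesten's criterion for the random exchange process shows that the exponent $1/2$ is optimal on the half-line. We also prove that a vertex-transitive graph is amenable iff its frog process is recurrent for every nontrivial i.i.d.\ initial configuration. Thus the critical density of a transitive graph is always finite, and it is positive iff the graph is nonamenable.
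\end{abstract}
\maketitle

\section{Introduction}
In a {\em frog process}, particles called frogs sleep on the sites of a graph. One additional frog starts a simple random walk at a site $o$. Whenever a sleeping frog is visited it wakes up and starts an independent walk of its own. The process is called {\em recurrent} if a.s.\ infinitely many different frogs visit $o$. Deciding between recurrence and transience is one of the basic problems about this model, see \cite{Pop03}, \cite{KZ17}. It has been studied on the line, on lattices and on trees, in each case by methods which use the particular geometry. To our knowledge it has not been known whether a large density of frogs gives recurrence on every Cayley graph, nor on which Cayley graphs every positive density does.

We answer both questions. First, for every infinite, connected, locally finite graph,
\begin{equation}\label{main1}
\text{$600\deg(x)$ frogs at each site $x$ make the process recurrent,}
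\end{equation}
see Theorem \ref{all}. That theorem also covers random numbers of frogs and mortal frogs, under an optimal condition on the tail of the lifetime. Second, a vertex-transitive graph is
\begin{equation}\label{main2}
\text{amenable\qquad iff\qquad the process is recurrent at every positive density,}
\end{equation}
see Theorem \ref{amen}. We begin with a review of what is known. (Precise definitions follow in the next section.)

{\bf The half-line and autoregressive processes.}
Our starting point is the work of Zerner \cite{Zer18}. It classifies contractive autoregressive processes and subcritical branching processes with immigration as recurrent or transient. (For critical autoregressive processes see \cite{AI23}, \cite{ABP24}.) In \cite[Section 3.1]{Zer18} this classification is applied to frogs with geometric lifetimes, of which i.i.d.\ numbers $Y_n$ sleep at the sites $n\ge0$. Let $\varrho$ be the probability that a frog ever gets to the right of its starting point, and let $y>0$ satisfy $P[Y_0\le y]>0$. It is shown there that a.s.\ finitely many frogs visit $0$ iff a.s.\ finitely many frogs are woken up, and that this happens iff
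\[\sum_{n\ge0}\prod_{m=0}^nP[Y_0\le y\varrho^{-m}]=\infty.\]
The prototype of this criterion is the following result, see Kesten's appendix to \cite{Lam70}, \cite{Kel06} and \cite[Section 1]{Zer18}.

\begin{pro}\label{kes}{\bf (Kesten, Kellerer)}
Consider the random exchange process $R_n=\max\{R_{n-1}-1,W_n\}$, where the $W_n$ are i.i.d., take values in $\N_0$ and vanish with positive probability. The state $0$ is recurrent iff $\sum_{n\ge0}\prod_{m=0}^nP[W_1\le m]=\infty$.
\end{pro}

If $W_n$ is the distance by which the frogs from $n$ advance to the right, then $R_n=0$ means that no frog from $\{0,\dots,n\}$ leaves this interval. The method relies on the fact that the visited set is an interval. We shall see that it nevertheless identifies the worst case: up to a constant factor in the density, the lifetimes which are needed on the half-line suffice on every graph.

{\bf Lattices.}
On $\Z^d$ the process is recurrent with one frog per site \cite{TW99}, and even at any positive density \cite{Pop01}. For frogs with drift see \cite{GS09}, \cite{DGHPW18}, \cite{KZ17}, and for mortal frogs see \cite{AMP02}.

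{\bf Trees.}
With one frog per site the process is recurrent on the binary tree and transient on the $d$-ary tree for $d\ge5$ \cite{HJJ17}. With Poisson numbers of frogs there is a critical density on the $d$-ary tree \cite{HJJ16}, and it is of order $d$ \cite{JJ16}. Hence the factor $\deg(x)$ in (\ref{main1}) has the right order. Michelen and Rosenberg established a phase transition for all nonamenable trees of bounded degree \cite{MR20} and for a class of Galton-Watson trees \cite{MR22}. The proofs of recurrence in these papers use that a tree falls apart when a site is removed.

{\bf General graphs.}
Kosygina and Zerner \cite{KZ17} proved a zero-one law for recurrence which covers transitive graphs. The closest analogue of our results that we know of is due to Hermon, Morris, Qin and Sly \cite{HMQS20}. In their social network model all walkers move from the start and become acquainted when they meet. They show that on amenable transitive graphs all walkers get linked at every density, whereas on nonamenable regular graphs there is a phase transition. Acquaintance is a symmetric relation, while waking up is not.

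The following heuristics lie behind (\ref{main1}). Let $S$ be the set of sites which are ever visited and suppose that it has a boundary.

{\em Step 1.} The product in Proposition \ref{kes} is the probability that no frog crosses a given edge. On any graph there is a similar product, taken over the random set $S$. We read it as the cost of an uncrossed edge.

{\em Step 2.} By reversibility, the logarithm of the cost of a boundary edge $e$ is proportional to the mean duration of an excursion of the walk from $e$ into $S$.

{\em Step 3.} The same excursion ends at another boundary edge. Thus boundary edges can be guessed by running random walks. Only the duration of the walk has to be guessed correctly, and this is much cheaper than the cost in Step 2.

{\em Step 4.} Excursions may return to edges which are already known. To get around this we merge groups of edges in rounds, and each group pays for its own link to the outside. A union bound then shows that an infinite $S$ has no boundary.

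Several ideas are borrowed. Easo, Severo and Tassion \cite{EST25} use random walk excursions to count cutsets in a Peierls argument for percolation. The rounds are those of Bor\r{u}vka's algorithm \cite{NMN01}, and the accounting resembles that of \cite{GW95}. The proof of (\ref{main2}) is of a different nature. It combines depth-first search, as used for random graphs in \cite{AKS81} and \cite{KS13}, with a fluctuation bound of Sparre Andersen type.

Section \ref{pre} contains the definitions and some elementary facts. In Section \ref{arb} we treat arbitrary graphs and compare them with the half-line. Section \ref{tra} deals with transitive graphs and with critical densities. Two bounds for simple random walk are proved in the appendix.

\section{Preliminaries}\label{pre}

\subsection{Notation}
Throughout, $G$ is an infinite, connected, locally finite simple graph with vertex set $V$, and $o\in V$. Under $P_x$, $X=(X_t)_{t\ge0}$ is a simple random walk started at $x$. Its transition probabilities are $p_t(x,y)$, and $\rho$ is the norm of its transition operator on $\ell^2(V,\deg)$.

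Oriented edges are written as $e=(e^-,e^+)$. For $U\subseteq V$ let $\vol(U):=\sum_{x\in U}\deg(x)$, let $\partial U$ be the set of oriented edges from $U$ to $V\setminus U$, and let $T_U:=\inf\{t\ge0:X_t\notin U\}$. The walk {\em exits through} $e$ if $T_U<\infty$ and $(X_{T_U-1},X_{T_U})=e$. Reversing paths gives, for $e\in\partial U$ and $t\ge1$,
\begin{equation}\label{rev}
\sum_{x\in U}\deg(x)P_x[T_U=t,\ X\text{ exits through }e]=P_{e^-}[T_U\ge t].
\end{equation}
For $B\subseteq\partial U$ and $j\in\N_0$ we define, suppressing $U$ in the notation,
\begin{align*}
g_j(B)&:=\sum_{e\in B}E_{e^-}\left[\min\{2^j,2^{-j}T_U\}\right],\qquad g(B):=\sum_{j\ge0}g_j(B),\\
\kappa_j(B)&:=\sum_{e\in B}P_{e^-}\left[T_U\le4^j,\ X\text{ exits through an edge of }\partial U\setminus B\right].
\end{align*}
Note that $g_j$ is additive, $g_j(\{e\})\ge2^{-j}$ and $g_0(\{e\})=1$.

\subsection{Frog processes}
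Let $\eta_x$, $x\in V$, be independent $\N_0$-valued random variables, the numbers of sleeping frogs. Each frog is assigned a {\em trajectory}. This is a simple random walk from its site, stopped after an independent number of steps which is distributed like a given $\N\cup\{\infty\}$-valued {\em lifetime} $\zeta$. One additional frog is awake from the beginning. Its trajectory $\xi$ starts at $o$. All trajectories are independent of each other and of $(\eta_x)_x$. The frogs are {\em immortal} if $\zeta=\infty$ a.s.

Let $C(x)$ be the smallest set which contains $x$ and which contains, with any site, the trajectories of all frogs sleeping at that site. Let $S$ be the union of the sets $C(x)$ over all sites $x$ of $\xi$. Then $S$ is the set of visited sites. It is connected and contains $o$, and the frogs which wake up are those sleeping in $S$.

We use the following assumptions on the lifetime and on the density, where $\la>0$.
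\begin{itemize}
\item[(LT)] $P[\zeta\ge t]\ge t^{-1/2}$ for all $t\in\N$.
\item[(D$_\la$)] $E[(1-h)^{\eta_x}]\le\exp(-\la h\deg(x))$ for all $h\in[0,1]$ and $x\in V$.
\end{itemize}
Immortal frogs satisfy (LT). Condition (D$_\la$) holds if $\eta_x\ge\la\deg(x)$ a.s.\ for all $x$, and also if each $\eta_x$ is Poisson distributed with mean at least $\la\deg(x)$.

For a measurable set $\Gamma$ of trajectories let $r_x(\Gamma)$ be the probability that a given frog from $x$ has its trajectory in $\Gamma$, and let $b_x(\Gamma)$ be the probability that at least one frog sleeping at $x$ does. Let $N(\Gamma)$ be the number of sites in $S$ at which such a frog sleeps. Part (a) of the next lemma replaces the product in Proposition \ref{kes}.

\begin{lemma}\label{expl}
Assume {\rm (D$_\la$)}. Then the following statements hold a.s.
\begin{enumerate}
\item[(a)] $E\left[\exp\left(\la\sum_{x\in S}\deg(x)r_x(\Gamma)\right);\,N(\Gamma)=0\ \big|\ \xi\right]\le1$.
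\item[(b)] $N(\Gamma)=\infty$ iff $\sum_{x\in S}b_x(\Gamma)=\infty$. In particular, $N(\Gamma)=\infty$ whenever $\sum_{x\in S}\deg(x)r_x(\Gamma)=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enumerate $V$. Let $x_n$ be the first site outside $\{x_1,\dots,x_{n-1}\}$ which lies on $\xi$ or on the trajectory of a frog from $x_1,\dots,x_{n-1}$. If there is none, we stop. Since only finitely many sites precede a given one, the sequence $(x_n)$ exhausts $S$. Let $\mathcal F_n$ be generated by $\xi$ and by the numbers and trajectories of the frogs from $x_1,\dots,x_n$. Then $x_n$ is $\mathcal F_{n-1}$-measurable. The event $A_n$ that some frog from $x_n$ has its trajectory in $\Gamma$ satisfies
\[P[A_n\mid\mathcal F_{n-1}]=b_{x_n}(\Gamma)\ge1-\exp(-\la\deg(x_n)r_{x_n}(\Gamma)).\]
Thus $\prod_{i\le n}{\bf 1}_{A_i^c}\exp(\la\deg(x_i)r_{x_i}(\Gamma))$, kept constant after stopping, is a nonnegative supermartingale which starts at 1. Fatou's lemma gives (a). Part (b) follows from L\'evy's conditional Borel-Cantelli lemma.
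\end{proof}

\begin{lemma}\label{cost}
Assume {\rm (LT)}. Let $U\subseteq V$ and $B\subseteq\partial U$, and let $\Gamma_B$ be the set of trajectories which cross an oriented edge of $B$. Then $\sum_{x\in U}\deg(x)r_x(\Gamma_B)\ge g(B)/4$.
\end{lemma}
\begin{proof}
We count only those frogs whose first exit from $U$ is through $B$. By (\ref{rev}) and (LT) the sum is at least
\[\sum_{e\in B}\sum_{t\ge1}t^{-1/2}P_{e^-}[T_U\ge t]\ \ge\ \sum_{e\in B}E_{e^-}\big[\sqrt{T_U}\,\big].\]
Moreover, $\sum_{j\ge0}\min\{2^j,2^{-j}T\}\le4\sqrt T$ for $T\in[1,\infty]$, as one sees by splitting the series at $2^j=\sqrt T$.
\end{proof}

\subsection{Recurrence and transience}
Let $\Gamma_v$ be the set of trajectories which visit $v\in V$. Consider the following events.
\begin{align}
\tag{F1}&\text{Infinitely many different frogs visit $o$.}\\
\tag{F2}&S=V.\\
\tag{F3}&\textstyle\sum_{x\in S}\deg(x)r_x(\Gamma_o)=\infty.
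\end{align}
The frog process is {\em recurrent} if (F1) has probability 1 and {\em transient} if (F1) has probability 0.

\begin{prop}\label{equi}
Assume {\rm (LT)}, and {\rm (D$_\la$)} for some $\la>0$. Then a.s.\ {\rm (F2)} implies {\rm (F3)} and {\rm (F3)} implies {\rm (F1)}. For immortal frogs the three events coincide a.s.
\end{prop}
\begin{proof}
\underline{(F2)$\Rightarrow$(F3):} Let $U$ be an infinite component of $V\setminus\{o\}$. Then $B:=\partial U$ is finite, $\Gamma_B\subseteq\Gamma_o$, and $\kappa_j(B)=0$ for all $j$. Lemma \ref{flux} of the appendix gives $g_j(B)\ge1/4$ for all $j$. Hence $g(B)=\infty$, and Lemma \ref{cost} yields the claim.

\underline{(F3)$\Rightarrow$(F1):} This is contained in Lemma \ref{expl} (b).

\underline{(F1)$\Rightarrow$(F2):} Let $v\in V$. For immortal frogs the strong Markov property gives $b_x(\Gamma_v)\ge r_o(\Gamma_v)b_x(\Gamma_o)$ for all $x$, where $r_o(\Gamma_v)>0$. By Lemma \ref{expl} (b), $N(\Gamma_o)=\infty$ therefore implies $N(\Gamma_v)=\infty$ and hence $v\in S$.
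\end{proof}

The following first moment bound is standard and amounts to a comparison with branching random walk, cf.\ \cite{HJJ16}, \cite{MR20}.

\begin{prop}\label{brw}
If $\mu:=\sup_xE[\eta_x]<(1-\rho)/\rho$ then the frog process is transient.
\end{prop}
\begin{proof}
The operator $H:=\sum_{t\ge1}p_t$ has norm at most $\rho/(1-\rho)$. If $x\in S$ then there are distinct sites $x_1,\dots,x_k=x$ such that $\xi$ visits $x_1$ and, for $i<k$, some frog from $x_i$ visits $x_{i+1}$. By independence, the expected number of sleeping frogs which wake up and visit $o$ is at most $\sum_{k\ge1}\mu^k\big((I+H)H^{k-1}(I+H)\big)(o,o)$. This is finite since $\mu\|H\|<1$.
\end{proof}

\section{Arbitrary graphs}\label{arb}

\begin{theorem}\label{all}{\bf (High density, arbitrary graph)}
Assume {\rm (LT)} and {\rm (D$_{600}$)}. Then a.s.
\begin{equation}\label{vol}
E[\vol(S);\,S\ne V\mid\xi]\le4.
\end{equation}
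Consequently, a.s.\ either $S$ is finite, or all frogs are woken up and infinitely many of them visit $o$. The second alternative has positive probability. If the frogs are immortal then it has probability 1, and so the frog process is recurrent.
\end{theorem}

The degrees need not be bounded. We have not tried to optimize the constant $600$.

For the proof we need a way of guessing finite sets of boundary edges without knowing $S$. A {\em link} $\ga$ from an oriented edge $e$ to an oriented edge $f$ consists of $e$, $f$ and a nearest-neighbor path $(x_1,\dots,x_\ell)$ with $x_1=e^-$ and $x_\ell=f^-$. Its {\em length} is $\ell\ge1$ and its {\em weight} is $w(\ga):=\prod_{i=1}^\ell\deg(x_i)^{-1}$. This is the probability that the walk started at $e^-$ follows the path and then crosses $f$. Hence the links of a given length which start from $e$ have total weight 1. Reversing $\ga$ yields a link from $f$ to $e$ of the same weight.

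A {\em sketch} $\si$ is a finite rooted plane tree whose nodes are labelled by distinct oriented edges of $G$, and in which each branch (i.e.\ edge of the tree) carries
\begin{itemize}
\item a {\em time stamp} $(j,r)$, consisting of integers $1\le r\le j$,
\item a link of length at most $4^j$ from the label of the parent to the label of the child,
\item a mark on one of its two ends.
\end{itemize}
We write $e(\si)$ for the label of the root, $B(\si)$ for the set of all labels, and $s(\si)$ for the sum of the numbers $j$ over all branches. Set
\[Q(\si):=2^{-7s(\si)}\prod_\ga w(\ga),\]
where the product runs over the links of $\si$.

Given the label of a parent, summing over the decorations of one branch, including the label of the child, yields the factor $\sum_{j\ge1}2j\,4^j2^{-7j}=64/961<1/8$. There are at most $4^n$ rooted plane trees with $n$ branches. Therefore,
\begin{equation}\label{prior}
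\sum_{\si:\,e(\si)=e}Q(\si)\le2\qquad\text{for every oriented edge $e$.}
\end{equation}
The main step is to show that the sketches which lie in the boundary of a large connected set are not too rare compared to their cost.

\begin{lemma}\label{key}
Let $U\subseteq V$ be connected, $e\in\partial U$, and $J\in\N_0$ with $2^J\le\vol(U)$. Then
\[\sum_{\si:\ e(\si)=e,\ B(\si)\subseteq\partial U}Q(\si)\exp\big(150\,g(B(\si))\big)\ \ge\ 2^{5(J+1)}.\]
\end{lemma}
\begin{proof}
Call a nonempty set $B\subseteq\partial U$ {\em $j$-heavy} if $g_j(B)>1/8$ and {\em $j$-light} otherwise. Singletons are $0$-heavy, and a $j$-light set has at most $2^{j-3}$ elements.

Let $1\le j\le J$ and let $B$ be $j$-light. Consider the links of length at most $4^j$ which lead inside $U$ from an edge of $B$ to an edge of $\partial U\setminus B$. Their total weight is $\kappa_j(B)$, which is at least $2^{-j-3}$ by Lemma \ref{flux}. Choose one of them, $\ga_{B,j}$, with probability proportional to its weight. Do this independently for all such pairs $(B,j)$. Then for every link $\ga$,
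\begin{equation}\label{samp}
P[\ga_{B,j}=\ga]\le2^{j+3}w(\ga)\le2^{4j}w(\ga).
\end{equation}

\underline{Construction of a forest:} We build a forest with node set $\partial U$, starting without any branches. Its components are called {\em clusters}. The construction runs through the rounds $(j,r)$, $1\le r\le j\le J$, in lexicographic order. The rounds $(j,1),\dots,(j,j)$ form {\em level} $j$. In round $(j,r)$ every $j$-light cluster $B$ {\em proposes} the link $\ga_{B,j}$. We go through the proposals in a fixed enumeration and add each one as a branch unless it would close a cycle. An added branch receives the time stamp $(j,r)$ and a mark on the end which lies in its proposer.

Every proposer is merged with another cluster in the round in which it proposes. In particular, no set proposes twice. A cluster which is $j$-light after round $(j,r)$ is a union of clusters which were $j$-light before that round, and hence of at least two of them. By induction it has at least $2^r$ elements. Since $2^j>2^{j-3}$, it follows that
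\begin{equation}\label{heavy}
\text{at the end of level $j$ all clusters are $j$-heavy.}
\end{equation}
This holds also for $j=0$, if the end of level 0 is understood as the start of the construction. Clusters may be infinite, but proposers are finite.

\underline{Extraction of a sketch:} We say that a sketch $\si$ {\em occurs} if
\begin{enumerate}
\item[(i)] it is a subtree of the final forest, rooted at $e$, with the inherited time stamps, marks and links, the links being reversed where necessary,
\item[(ii)] $B(\si)$ is $j$-heavy for all $j=0,\dots,J$, and
\item[(iii)] with each branch it contains all nodes and branches of the cluster which proposed this branch.
\end{enumerate}
At least one sketch occurs. Indeed, by (\ref{heavy}) the final cluster of $e$ contains a finite subtree which contains $e$ and satisfies (ii). Add to this subtree the proposers of all its branches. The result is a finite subtree. It satisfies (iii), because a branch inside a cluster was proposed by a part of that cluster.

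Suppose that $\si$ occurs. By (ii),
\begin{equation}\label{big}
g(B(\si))\ge(J+1)/8.
\end{equation}
Fix $1\le i\le J$. Let $n_i$ be the number of those clusters present at the end of level $i-1$ which are contained in $B(\si)$. By (\ref{heavy}), $n_i\le8g_{i-1}(B(\si))$. Now consider the proposers of the branches of $\si$ which belong to levels $j\ge i$. They are distinct, any two of them are nested or disjoint, and by (iii) each of them is a nonempty union of some of these $n_i$ clusters. Hence there are at most $2n_i$ of them. Summing over $i$ gives
\begin{equation}\label{amort}
s(\si)\le\sum_{i=1}^J2n_i\le16\,g(B(\si)).
\end{equation}

\underline{Union bound:} Let $\mathcal S$ be the set of sketches which occur with positive probability. The inequalities (\ref{big}) and (\ref{amort}) involve only $\si$ and $U$, so they hold for all $\si\in\mathcal S$.

Due to (iii), the proposer of a branch can be read off from $\si$ alone. It is the component of the marked end in the forest formed by the branches of $\si$ with earlier time stamps. Thus the occurrence of $\si$ prescribes for each branch the value of one variable $\ga_{B,j}$, and different branches concern different variables. By independence, (\ref{samp}), the invariance of $w$ under reversal, and (\ref{amort}),
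\[P[\si\text{ occurs}]\le2^{4s(\si)}\prod_\ga w(\ga)=2^{11s(\si)}Q(\si)\le2^{176\,g(B(\si))}Q(\si).\]
The sum of the left-hand side over $\si\in\mathcal S$ is at least 1. By (\ref{big}), $2^{40g(B(\si))}\ge2^{5(J+1)}$. Therefore $\sum_{\si\in\mathcal S}Q(\si)2^{216\,g(B(\si))}\ge2^{5(J+1)}$. Since $216\ln2<150$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Define a strictly positive probability distribution on the oriented edges by
\[\nu(e):=\sum_{t\ge1}\frac{P_o[(X_{t-1},X_t)=e]}{t(t+1)}\]
and set
\[Z:=\sum_\si\nu(e(\si))\,Q(\si)\,{\bf 1}_{\{N(\Gamma_{B(\si)})=0\}}\exp\Big(600\sum_{x\in S}\deg(x)r_x(\Gamma_{B(\si)})\Big).\]
Lemma \ref{expl} (a) and (\ref{prior}) give $E[Z\mid\xi]\le2$. For (\ref{vol}) it is therefore enough to show that $Z\ge\vol(S)/2$ on the event $\{S\ne V\}$.

No frog from $S$ crosses an edge of $\partial S$. Hence $N(\Gamma_B)=0$ for all $B\subseteq\partial S$. Lemmas \ref{cost} and \ref{key} are deterministic statements, so we may apply them to $U=S$. They yield
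\begin{equation}\label{Z}
Z\ge\nu(\partial S)\,2^{5(J+1)}\qquad\text{whenever $2^J\le\vol(S)$.}
\end{equation}
If $S$ is infinite and $S\ne V$ then $\nu(\partial S)>0$, and (\ref{Z}) gives $Z=\infty$.

For a finite connected set $U\ni o$, the mean exit time $E_o[T_U]$ is at most $\vol(U)$ times the effective resistance between $o$ and $V\setminus U$, see \cite[Chapter 2]{LP16}. This resistance is at most $|U|$. Hence $E_o[T_U]\le\vol(U)^2$, and by Jensen's inequality
\[\nu(\partial U)\ge E_o\left[\frac1{2T_U^2}\right]\ge\frac1{2\vol(U)^4}.\]
For finite $S$ we choose $J$ in (\ref{Z}) such that $2^J\le\vol(S)<2^{J+1}$ and obtain $Z\ge\vol(S)/2$. This proves (\ref{vol}).

By (\ref{vol}), a.s.\ $S$ is finite or equal to $V$. In the latter case (F1) holds by Proposition \ref{equi}. Due to (LT), $\xi$ visits at least five sites with positive probability, and on this event (\ref{vol}) gives $P[S\ne V\mid\xi]\le4/5$. If the frogs are immortal then $\xi$ a.s.\ visits infinitely many sites, so that $S$ is infinite.
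\end{proof}

\subsection{Comparison with mortal frogs on the half-line}
Proposition \ref{kes} shows that the exponent in (LT) cannot be increased, and that (D$_{600}$) cannot be replaced by (D$_{1/4}$).

\begin{prop}\label{line}
Let $G$ be the half-line $\N_0$ and let $\eta_x$ be Poisson distributed with mean $\la\deg(x)$. Suppose that $P[\zeta\ge t]=t^{-1/2}$ for all $t\in\N$ and $\la\le1/4$, or that $P[\zeta\ge t]=o(t^{-1/2})$ and $\la$ is arbitrary. Then $S$ is a.s.\ finite.
\end{prop}
\begin{proof}
The walk on $\N_0$ is the modulus of the walk on $\Z$. By Kolmogorov's inequality a frog from $n$ reaches $n+k$ with probability at most
\[E[\min\{1,\zeta/k^2\}]=k^{-2}\sum_{t=1}^{k^2}P[\zeta\ge t].\]
This is at most $2/k$ in the first case and $o(1/k)$ in the second. In both cases the number of frogs from $n$ which reach $n+k$ is Poisson distributed with mean at most $1/k$ for all large $k$, uniformly in $n$, and with mean at most $2\la$ for all $k$.

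Hence the maximal advances of the frogs from the sites $n\ge1$ are dominated by i.i.d.\ random variables $W_n$ with unbounded support, $P[W_1=0]>0$, and $P[W_1\le m]=e^{-1/(m+1)}$ for large $m$. The series in Proposition \ref{kes} diverges. The chain $R$ is irreducible, so it a.s.\ hits $0$ from any initial state. Let $R_0$ be the largest site on $\xi$ and on the trajectories from $0$. Then $R_n=0$ implies $S\subseteq\{0,\dots,n\}$.
\end{proof}

\section{Transitive graphs}\label{tra}
In this section the frogs are immortal and the $\eta_x$ are i.i.d. A graph of bounded degree is {\em amenable} if $\inf|\partial K|/|K|=0$, where the infimum runs over all finite nonempty $K\subseteq V$. This is equivalent to $\rho=1$, see \cite[Chapter 6]{LP16}.

\begin{theorem}\label{amen}{\bf (Low density, transitive graph)}
Let $G$ be vertex-transitive. Then the following three assertions are equivalent.
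\begin{align}
\tag{AM}&\text{$G$ is amenable.}\\
\tag{AR}&\text{The frog process is recurrent whenever $P[\eta_o\ge1]>0$.}\\
\tag{PR}&\text{The frog process is recurrent whenever $\eta_o$ is Poisson with mean $>0$.}
\end{align}
\end{theorem}

We need a zero-one law, which is essentially a special case of \cite{KZ17}. Since we start with an additional frog, we include a proof.

\begin{lemma}\label{01}
If $G$ is vertex-transitive then $\theta:=P[S=V]\in\{0,1\}$.
\end{lemma}
\begin{proof}
Let $A_n$ be the event that $\bigcup_{t\ge n}C(\xi_t)=V$. Then $A_n\subseteq A_0$, and $P[A_n]=\theta$ by transitivity. Hence $P[A_0\cap A_n]=\theta$.

Given $\eps>0$, choose $k$ and an event $A_0'$ with $P[A_0\triangle A_0']<\eps$ which depends only on $\xi_0,\dots,\xi_k$ and on the frogs sleeping within distance $k$ of $o$. Transport $A_0'$ by a time shift of $\xi$ and an automorphism which maps $o$ to $\xi_n$. This gives an event $A_n'$ with $P[A_n\triangle A_n']<\eps$. Suppose that $n\ge k$ and that $\xi_n$ has distance more than $2k$ from $o$. Then the conditional probability of $A_n'$, given $\xi_0,\dots,\xi_n$ and the frogs within distance $k$ of $o$, equals $P[A_0']$. Since $G$ is infinite, the condition on $\xi_n$ holds with probability tending to 1. Thus $P[A_0'\cap A_n']\to P[A_0']^2$, and so $|\theta-\theta^2|\le4\eps$.
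\end{proof}

\begin{proof}[Proof of Theorem \ref{amen}]
\underline{(AR)$\Rightarrow$(PR)$\Rightarrow$(AM):} The first implication is trivial. The second one follows from Proposition \ref{brw}.

\underline{(AM)$\Rightarrow$(AR):} Let $D$ be the degree of $G$ and $q:=P[\eta_o\ge1]>0$. Since $E[(1-h)^{\eta_o}]\le1-qh$, condition (D$_{q/D}$) holds, and Proposition \ref{equi} applies. If the walk $X$ is recurrent then $\xi$ visits every site and we are done. So let $X$ be transient.

Fix $k\in\N$ and set $L:=\lceil32k/q^2\rceil$. We claim that
\begin{equation}\label{claim}
m_L:=E\Big[\sum_{t=1}^L\sum_{y\in C(o)}p_t(o,y)\Big]\ge\frac{kq}4\ge\frac{q^3L}{132}.
\end{equation}
To prove this we explore a finite set $K\subseteq V$ by depth-first search, using only the first frog of each occupied site. At any time each site of $K$ is {\em new}, {\em on the stack}, or {\em finished}. Initially all sites are new. Whenever the stack is empty we put the first new site, in some fixed order, on it. When a site $x$ is put on the stack we proceed as follows.
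\begin{itemize}
\item If $\eta_x=0$ then $x$ is finished at once. Otherwise we {\em launch} the frog of $x$, i.e.\ we start revealing its steps in $G$ one at a time.
\item If this frog steps on a new site $y\in K$ then it is halted and $y$ is put on top of the stack. As soon as $y$ is finished, the frog of $x$ is launched again, now from $y$.
\item If the frog makes $L$ steps after a launch without meeting a new site then $x$ is finished.
\end{itemize}
Finished sites leave the stack. The search ends after finitely many steps with all sites finished.

Write $z\succeq y$ if $z\in K$ is finished no earlier than $y\in K$. Let $K_y$ be the set of sites which are still new when $y$ is finished. If $z\succeq y$ and $z\notin K_y$ then $z=y$ or $z$ lies below $y$ on the stack. Each site on the stack, except the lowest, has been visited by the frog of the site directly below it. Therefore,
\begin{equation}\label{stack}
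z\succeq y\quad\text{and}\quad z\notin K_y\qquad\text{imply}\qquad y\in C(z).
\end{equation}

In the following, $P_y$ refers to an independent walk, while the outcome of the search is kept fixed. Set $a_y:=P_y[X_1,\dots,X_L\notin K_y]$. Given the past of the search, a launch from $y$ is the last launch of its frog with the probability that a walk from $y$ avoids the currently new sites for $L$ steps. These sites include $K_y$, so this probability is at most $a_y$. There are at most two launches from $y$, one of its own frog and one of the frog which found $y$. Each occupied site of $K$ accounts for exactly one last launch. Taking expectations we obtain
\begin{equation}\label{launch}
q|K|\le2E\Big[\sum_{y\in K}a_y\Big].
\end{equation}

Let $f_y$ be the $P_y$-probability that $X_1,\dots,X_L\in K$ and that $X_t\succeq y$ for fewer than $k$ times $t\in\{1,\dots,L\}$. Lemma \ref{rec} of the appendix and the choice of $L$ give $\sum_{y\in K}f_y\le q|K|/4$. Since the counting measure is stationary, $\sum_{y\in K}P_y[T_K\le L]\le L|\partial K|/D$. By (\ref{stack}),
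\[\sum_{t=1}^L\sum_{z\in K}p_t(y,z){\bf 1}_{\{y\in C(z)\}}\ \ge\ k\big(a_y-f_y-P_y[T_K\le L]\big).\]
We sum over $y\in K$ and take expectations. Since $p_t(y,z)=p_t(z,y)$ and $G$ is transitive, the left-hand side becomes at most $|K|m_L$. Together with (\ref{launch}) this yields
\[m_L\ge k\left(\frac q2-\frac q4-\frac{L|\partial K|}{D|K|}\right).\]
By (AM) the last term can be made arbitrarily small. As $L\le33k/q^2$, (\ref{claim}) follows.

The random variables $L^{-1}\sum_{t=1}^L\sum_{y\in C(o)}p_t(o,y)$ take values in $[0,1]$. By (\ref{claim}) and Fatou's lemma their upper limit as $k\to\infty$ has positive expectation. Since $C(o)\subseteq S$, we conclude that with positive probability
\[\infty=\sum_{y\in S}\sum_{t\ge0}p_t(y,o)=\Big(\sum_{t\ge0}p_t(o,o)\Big)\sum_{y\in S}r_y(\Gamma_o).\]
The first factor on the right is finite because $X$ is transient. Hence (F3) has positive probability. By Proposition \ref{equi} and Lemma \ref{01}, (F1) has probability 1.
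\end{proof}

\subsection{An application to critical densities}
Now let the $\eta_x$ be Poisson distributed with mean $\mu>0$. Part (a) of the following result extends the phase transition found in \cite{MR20} from trees to arbitrary graphs.

\begin{cor}\label{crit}
Let $G$ have maximal degree $D<\infty$.
\begin{enumerate}
\item[(a)] The frog process is transient if $\mu<(1-\rho)/\rho$ and recurrent if $\mu\ge600D$. In particular, both phases exist if $G$ is nonamenable.
\item[(b)] If $G$ is vertex-transitive then there is $\mu_c\in[0,600D]$ such that the process is transient for $\mu<\mu_c$ and recurrent for $\mu>\mu_c$. Moreover, $\mu_c=0$ iff $G$ is amenable.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) combines Proposition \ref{brw} and Theorem \ref{all}. For (b) note that the probability of (F1) is nondecreasing in $\mu$. It equals 0 or 1 by Proposition \ref{equi} and Lemma \ref{01}. The remaining claims follow from (a) and Theorem \ref{amen}.
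\end{proof}

\section*{Appendix. Two bounds for simple random walk}
The first bound says that excursions from a set of boundary edges either find other boundary edges quickly or last long.

\begin{lemma}\label{flux}{\bf (Excursion bound)}
Let $U\subseteq V$ be connected, let $B\subseteq\partial U$ be finite and nonempty, and let $j\in\N_0$ satisfy $2^j\le\vol(U)$. Then $2^j\kappa_j(B)+g_j(B)\ge1/4$.
\end{lemma}
\begin{proof}
Set $a:=2^j$, $z:=(1+a^{-2})^{-1}$ and
\[h(x):=E_x[z^{T_U};\ X\text{ exits through an edge of }B],\qquad x\in U.\]
By (\ref{rev}), $\sum_{x\in U}\deg(x)h(x)\le|B|\sum_{t\ge1}z^t<\infty$. Hence the sums below converge absolutely. Conditioning on the first step gives
\[(1+a^{-2})\deg(x)h(x)=\sum_{y\in U,\,y\sim x}h(y)+\#\{e\in B:e^-=x\}.\]
Multiply by $h(x)$, sum over $x\in U$, and add $\sum_{e\in B}(1-2h(e^-))$ on both sides. The result is
\begin{align}\label{energy}
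\mathcal E:=\sum_{e\in B}(1-h(e^-))&=\sum_{\{x,y\}\subseteq U,\,x\sim y}(h(x)-h(y))^2+\sum_{e\in B}(1-h(e^-))^2\\
&\quad+\sum_{e\in\partial U\setminus B}h(e^-)^2+a^{-2}\sum_{x\in U}\deg(x)h(x)^2.\nonumber
\end{align}
We have $1-z^t\le t/a^2$. Distinguishing the cases $T_U\le a^2$ and $T_U>a^2$, we get $\mathcal E\le\kappa_j(B)+g_j(B)/a$. It remains to show that $\mathcal E\ge1/(4a)$.

Fix $e\in B$. Let $U'$ be the set of sites which can be reached from $e^-$ inside $U$ in fewer than $a$ steps. Either $U'=U$ or $|U'|\ge a$. In both cases $\vol(U')\ge a$. If $h\ge1/2$ on $U'$ then the last term in (\ref{energy}) is at least $1/(4a)$. Otherwise there is a self-avoiding path $e^-=x_1,\dots,x_n$ in $U$ with $n\le a$ and $h(x_n)<1/2$. By the Cauchy-Schwarz inequality and (\ref{energy}),
\[\frac14\le n\Big((1-h(x_1))^2+\sum_{i=1}^{n-1}(h(x_i)-h(x_{i+1}))^2\Big)\le a\mathcal E.\qedhere\]
\end{proof}

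The second bound says that for any ordering of the sites a symmetric walk rarely stays below its starting point.

\begin{lemma}\label{rec}{\bf (Fluctuation bound)}
Let $G$ be regular, let $\succeq$ be a total order on a finite set $K\subseteq V$, and let $k,L\in\N$. For $y\in K$ set
\[f_y:=P_y\big[X_1,\dots,X_L\in K,\ \#\{1\le t\le L:X_t\succeq y\}<k\big].\]
Then $\sum_{y\in K}f_y\le|K|\sqrt{2k/(L+1)}$.
\end{lemma}
\begin{proof}
Define a $\si$-finite measure $M$ on paths $(X_t)_{t\in\Z}$ by choosing $X_0$ according to the counting measure and running two independent walks from $X_0$. Since $p_1$ is symmetric, $M$ is invariant under time shifts.

Call $s\in\Z$ {\em high} if $X_t\in K$ for all $t$ with $|t-s|\le L$ and fewer than $2k$ of these times $t\ne s$ satisfy $X_t\succeq X_s$. Then $M[s\text{ is high}]=M[0\text{ is high}]\ge\sum_{y\in K}f_y^2$.

At most $2k$ of the times $0,\dots,L$ are high. Indeed, if $s$ is a high time among them with minimal $X_s$, then all other high times $t$ among them satisfy $X_t\succeq X_s$. Moreover, none of these times is high unless $X_0\in K$. Hence $(L+1)\sum_{y\in K}f_y^2\le2k|K|$, and the Cauchy-Schwarz inequality completes the proof.
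\end{proof}

\begin{thebibliography}{DGHPW18}
\bibitem[ABP24]{ABP24} R.\ Aoun, S.\ Brofferio and M.\ Peign\'e. Recurrence of multidimensional affine recursions in the critical case. arXiv:2408.03853.
\bibitem[AI23]{AI23} G.\ Alsmeyer and A.\ Iksanov. Recurrence and transience of random difference equations in the critical case. {\em Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} 59 (2023).
\bibitem[AKS81]{AKS81} M.\ Ajtai, J.\ Koml\'os and E.\ Szemer\'edi. The longest path in a random graph. {\em Combinatorica} 1 (1981).
\bibitem[AMP02]{AMP02} O.\ Alves, F.\ Machado and S.\ Popov. Phase transition for the frog model. {\em Electron.\ J.\ Probab.} 7 (2002).
\bibitem[DGHPW18]{DGHPW18} C.\ D\"obler, N.\ Gantert, T.\ H\"ofelsauer, S.\ Popov and F.\ Weidner. Recurrence and transience of frogs with drift on $\Z^d$. {\em Electron.\ J.\ Probab.} 23 (2018).
\bibitem[EST25]{EST25} P.\ Easo, F.\ Severo and V.\ Tassion. Counting minimal cutsets and $p_c<1$. {\em Forum Math.\ Pi} (2025).
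\bibitem[GS09]{GS09} N.\ Gantert and P.\ Schmidt. Recurrence for the frog model with drift on $\Z$. {\em Markov Process.\ Related Fields} 15 (2009).
\bibitem[GW95]{GW95} M.\ Goemans and D.\ Williamson. A general approximation technique for constrained forest problems. {\em SIAM J.\ Comput.} 24 (1995).
\bibitem[HJJ16]{HJJ16} C.\ Hoffman, T.\ Johnson and M.\ Junge. From transience to recurrence with Poisson tree frogs. {\em Ann.\ Appl.\ Probab.} 26 (2016).
\bibitem[HJJ17]{HJJ17} C.\ Hoffman, T.\ Johnson and M.\ Junge. Recurrence and transience for the frog model on trees. {\em Ann.\ Probab.} 45 (2017).
\bibitem[HMQS20]{HMQS20} J.\ Hermon, B.\ Morris, C.\ Qin and A.\ Sly. The social network model on infinite graphs. {\em Ann.\ Appl.\ Probab.} 30 (2020).
\bibitem[JJ16]{JJ16} T.\ Johnson and M.\ Junge. The critical density for the frog model is the degree of the tree. {\em Electron.\ Commun.\ Probab.} 21 (2016).
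\bibitem[Kel06]{Kel06} H.\ G.\ Kellerer. Random dynamical systems on ordered topological spaces. {\em Stoch.\ Dyn.} 6 (2006).
\bibitem[KS13]{KS13} M.\ Krivelevich and B.\ Sudakov. The phase transition in random graphs: a simple proof. {\em Random Structures Algorithms} 43 (2013).
\bibitem[KZ17]{KZ17} E.\ Kosygina and M.\ P.\ W.\ Zerner. A zero-one law for recurrence and transience of frog processes. {\em Probab.\ Theory Related Fields} 168 (2017).
\bibitem[Lam70]{Lam70} J.\ Lamperti. Maximal branching processes and `long-range percolation'. {\em J.\ Appl.\ Probab.} 7 (1970).
\bibitem[LP16]{LP16} R.\ Lyons and Y.\ Peres. {\em Probability on Trees and Networks.} Cambridge University Press, 2016.
\bibitem[MR20]{MR20} M.\ Michelen and J.\ Rosenberg. The frog model on non-amenable trees. {\em Electron.\ J.\ Probab.} 25 (2020).
\bibitem[MR22]{MR22} M.\ Michelen and J.\ Rosenberg. The frog model on Galton-Watson trees. {\em Ann.\ Appl.\ Probab.}
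\bibitem[NMN01]{NMN01} J.\ Ne\v{s}et\v{r}il, E.\ Milkov\'a and H.\ Ne\v{s}et\v{r}ilov\'a. Otakar Bor\r{u}vka on minimum spanning tree problem. {\em Discrete Math.} 233 (2001).
\bibitem[Pop01]{Pop01} S.\ Popov. Frogs in random environment. {\em J.\ Statist.\ Phys.} 102 (2001).
\bibitem[Pop03]{Pop03} S.\ Popov. Frogs and some other interacting random walks models. {\em Discrete Math.\ Theor.\ Comput.\ Sci.\ Proc.} AC (2003).
\bibitem[TW99]{TW99} A.\ Telcs and N.\ Wormald. Branching and tree indexed random walks on fractals. {\em J.\ Appl.\ Probab.} 36 (1999).
\bibitem[Zer18]{Zer18} M.\ P.\ W.\ Zerner. Recurrence and transience of contractive autoregressive processes and related Markov chains. {\em Electron.\ J.\ Probab.} 23 (2018), no.\ 27. Section numbers refer to the 2016 preprint, arXiv:1608.01394.
\end{thebibliography}

\end{document}
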